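\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Lp}{\mathcal{L}^{\mathrm{per}}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[The KPZ equation on a large torus in all regimes]{Fluctuations of the KPZ equation\\ on a large torus in all regimes}
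\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the stationary KPZ equation on a torus of size $L$, we prove that the height at the origin has variance of order $tL^{-1/2}+t^{2/3}$, uniformly in $t,L\ge1$. We show that the limit law is Gaussian, the periodic KPZ fixed point, or Baik--Rains, according to whether $L/t^{2/3}$ tends to zero, a positive constant, or infinity. We also prove the Brunet--Derrida formula for the diffusion constant.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $\eta$ be a spacetime white noise on $\R_+\times\T_L$, where $\T_L=\R/L\Z$, and let $B$ be an independent standard Brownian bridge on $[0,L]$. Both are extended periodically to $\R$. We study the Cole--Hopf solution $h=\log\U$ of the KPZ equation, where
\begin{equation}\label{e.she}
\partial_t\U=\tfrac12\Delta\U+\U\eta,\qquad \U(0,\cdot)=e^{B}.
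\end{equation}
The profile $B_t\coloneqq h(t,\cdot)-h(t,0)$ is a Brownian bridge for every $t$ \cite{BG97,FQ15}, and
\begin{equation}\label{e.mean}
\E h(t,x)=-\gamma_Lt,\qquad \gamma_L=\frac1{24}+\frac1{2L};
\end{equation}
see Remark~\ref{r.mean}. Throughout, $\|\cdot\|_p$ is the $L^p(\Pb)$ norm for $p<\infty$, and $\|\cdot\|_\infty$ is the supremum norm in space. Constants $C,c>0$ never depend on $t,L,x$, and $\asymp$ denotes a two-sided bound with such constants.

For $L=\lambda t^\alpha$, Dunlap, Gu and Komorowski \cite{DGK23} proved that $\Var h(t,x)\asymp t^{1-\alpha/2}$ if $\alpha<2/3$, or if $\alpha=2/3$ and $\lambda$ is small. They conjectured that $\Var h(t,0)\asymp t^{2/3}$ for all $\alpha\ge2/3$ and $\lambda>0$. Our first result contains this conjecture.

\begin{theorem}\label{t.var}
Let $p\in[1,\infty)$. With constants depending only on $p$,
\begin{equation}\label{e.main}
\|h(t,x)-\E h(t,x)\|_p^2\asymp\frac{t}{\sqrt L}+t^{2/3}+|x|
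\qquad\text{for all }t\ge1,\ L\ge1,\ |x|\le L/2.
\end{equation}
\end{theorem}

The second result evaluates the diffusion constant $\sigma_L^2=\lim_{t\to\infty}t^{-1}\Var h(t,0)$, which was shown in \cite{DGK23} to be of order $L^{-1/2}$.

\begin{theorem}\label{t.sigma}
For every $L>0$,
\begin{equation}\label{e.BD}
\sigma_L^2=\frac1{L^2}\int_0^\infty\phi^2e^{-\phi^2/L}\coth(\phi/2)\,d\phi.
\end{equation}
In particular, $\frac{\sqrt\pi}{4\sqrt L}\le\sigma_L^2\le\frac{\sqrt\pi}{4\sqrt L}+\frac1L$.
\end{theorem}

The third result gives the limit laws. Write $\T=\T_1$. Let $\Lp$ be the periodic directed landscape on $\T$ of Aggarwal, Corwin and Schmid \cite{ACS26}, and let $\fb$ be $\sqrt2$ times an independent standard bridge on $[0,1]$. The periodic KPZ fixed point started from $\fb$ is
\[
\fh(\tau,x)=\max_{y\in\T}\big[\fb(y)+\Lp(y,0;x,\tau)\big].
\]
We compare it with the rescaled height
\begin{equation}\label{e.scale}
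\fh_L(\tau,x)=\sqrt{2/L}\,\Big[h(\tau T_L,Lx)+\frac{\tau T_L}{24}\Big],\qquad T_L=\frac{L^{3/2}}{\sqrt2}.
\end{equation}

\begin{theorem}\label{t.limit}
\leavevmode
\begin{enumerate}
\item[(i)] \emph{Super-relaxation regime.} For all $L\ge1$ and $t\ge L^{3/2}$, the Wasserstein distance satisfies
\[
d_W\Big(\frac{h(t,0)+\gamma_Lt}{\sigma_L\sqrt t},\,N(0,1)\Big)\le C\Big(\frac{L^{3/2}}t\Big)^{1/4}.
\]
\item[(ii)] \emph{Relaxation regime.} As $L\to\infty$, the finite-dimensional distributions of $\fh_L$ on $(0,\infty)\times\T$ converge to those of $\fh$.
\item[(iii)] \emph{Sub-relaxation regime.} If $t\to\infty$ and $L/t^{2/3}\to\infty$, then
\[
\frac{h(t,0)+t/24}{(t/2)^{1/3}}\Rightarrow\chi,
\]
where $\chi$ has the Baik--Rains distribution $F_0$.
\end{enumerate}
All moments converge as well, in \textup{(i)} as $t/L^{3/2}\to\infty$.
\end{theorem}

Thus, as $t,L\to\infty$ with $L/t^{2/3}\to\lambda\in[0,\infty]$,
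\[
\Var h(t,0)\sim
\begin{cases}
\frac{\sqrt\pi}{4}\,tL^{-1/2},&\lambda=0,\\[2pt]
\frac\lambda2\Var\big[\fh(\sqrt2\lambda^{-3/2},0)\big]\,t^{2/3},&0<\lambda<\infty,\\[2pt]
2^{-2/3}\Var[\chi]\,t^{2/3},&\lambda=\infty.
\end{cases}
\]

\subsection{Context}
The two extreme geometries are well understood. On a fixed torus the height satisfies a central limit theorem \cite{GK21}. On the line, the $t^{2/3}$ variance is due to Bal\'azs, Quastel and Sepp\"al\"ainen \cite{BQS11}, the Baik--Rains limit to Borodin, Corwin, Ferrari and Vet\H{o} \cite{BCFV15}, and convergence to the directed landscape to Wu \cite{Wu23}. Between them, the closest work is \cite{DGK23}, whose decomposition of the height is our starting point. Its method was adapted to the open KPZ equation in \cite{CDZ25}; see also the survey \cite{GK24}. We are not aware of an earlier limit law for \eqref{e.she} with $L$ growing as a power of $t$.

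More is known for exclusion processes on a ring. Their diffusion constants were computed in \cite{DEM93,DM97}. Exact formulas give the limit laws of TASEP \cite{BL16,BL18,Liu18,BLS22} and led to the construction of the periodic KPZ fixed point in \cite{BLL26}. In \cite{ACS26}, $\Lp$ is built by gluing whole-line landscapes, and periodic ASEP and exponential last passage percolation are shown to have the corresponding limits. The KPZ equation is named there as a further direction. Theorem~\ref{t.limit}(ii) treats it by a different argument.

Formula \eqref{e.BD} was predicted by Brunet and Derrida \cite{BD00} using the replica method. Barraquand and Le Doussal \cite{BLD25} rederived it, also non-rigorously, in the form of a derivative in $L$. That form suggested our proof.

\subsection{Ingredients of the proof}
Theorem~\ref{t.sigma} comes from two Gaussian integrations by parts. The bridges in the formula of \cite{DGK23} for $\sigma_L^2$ have correlation $1/2$, and at this value the cubic terms cancel by symmetry. A weighted version of the same identity bounds all moments of the martingale part of the height, and this gives the Gaussian limit.

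The remainder in the decomposition of \cite{DGK23} is an increment of a stationary process. We show that its variance is at most twice the mean displacement of the polymer endpoint. This takes the place of the whole-line identity between variance and displacement. We then close the estimate, and prove the lower bound, by tilting the initial data, following \cite{CG06,BQS11}. For a related use of Gaussian integration by parts, see \cite{GT24}. A dyadic argument in the style of \cite{BSS14} confines the polymer to a strip and allows comparison with the line.

In the relaxation regime, this comparison describes a short time step on every proper arc of the circle, but not on the whole circle. As in \cite{ACS26}, the problem is to pass from local to global information. We use Lindeberg's replacement method together with inclusion--exclusion over finitely many arcs. The only term that is not local requires many near-maxima of a Brownian bridge, and it is negligible.

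Theorems~\ref{t.var}, \ref{t.sigma} and \ref{t.limit}(i) use no exact formula for the KPZ equation other than its invariant measure. Parts (ii) and (iii) of Theorem~\ref{t.limit} rely on known scaling limits, which are stated where they are used.

\subsection{Organization of the paper}
Section~\ref{s.sigma} proves Theorem~\ref{t.sigma}, and Section~\ref{s.clt} proves Theorem~\ref{t.limit}(i). The variance bounds are in Section~\ref{s.var}. Section~\ref{s.conf} completes the proof of Theorem~\ref{t.var} and treats the sub-relaxation regime. Section~\ref{s.relax} treats the relaxation regime, and Section~\ref{s.disc} discusses extensions.

\section{A closed formula for the diffusion constant}\label{s.sigma}

In this section, integrals and convolutions are over $\T_L$ unless stated otherwise. Define periodic functions by
\[
g(x)=\frac L{12}-\frac{x(L-x)}{2L},\qquad k(x)=\frac12-\frac xL,\qquad x\in[0,L).
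\]
Direct computation, with Fourier series for the last identity, gives
\begin{equation}\label{e.gk}
k=-g',\qquad k'=\delta-\frac1L,\qquad k^2=\frac1{12}+\frac{2g}L,\qquad
\int(k*f_1)(k*f_2)=\int f_1\,(g*f_2).
\end{equation}
The process $b=B-L^{-1}\int B$ is stationary and Gaussian, with covariance function $g$. Let $w_1,w_2$ be independent copies of $b$, and set
\[
V_j=b+w_j,\qquad \rho_j=\frac{e^{V_j}}{\int e^{V_j}},\qquad
a(B)=\E\Big[\int\rho_1\rho_2\,\Big|\,B\Big].
\]
By \cite[Corollary 2.3 and Proposition 3.1]{DGK23}, recalled in the next section, $\sigma_L^2=\E a(B)$.

\begin{proposition}\label{p.ibp}
Let $n\ge0$ be an integer and $\Theta=\|b\|_\infty^{2n}$. Then
\begin{equation}\label{e.ibp}
\E\Big[\Theta\int\rho_1\rho_2\Big]=\E\Big[\Theta\Big(\frac1L+\frac1{2L}\int\rho_1V_1\Big)\Big]+r_n,
\end{equation}
where $r_0=0$ and $|r_n|\le Cn\,\E\|b\|_\infty^{2n-1}$ for $n\ge1$.
\end{proposition}

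We first draw the consequences. Since $\int\rho_1V_1\le\|V_1\|_\infty$ and $\|B\|_\infty\le2\|b\|_\infty$, Brownian scaling gives
\begin{equation}\label{e.weight}
\E\big[a(B)\|B\|_\infty^{2n}\big]\le C_nL^{n-1/2},\qquad L\ge1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.sigma}]
Let $F(L)=\E\log\int e^{V_1}$. By scaling, $F(L)=\log L+\E\log\int_0^1e^{\sqrt LV}$, where $V$ is the process $V_1$ for the unit torus. Differentiating, and using \eqref{e.ibp} with $n=0$, we get
\[
F'(L)=\frac1L+\frac1{2L}\E\int\rho_1V_1=\sigma_L^2.
\]
Adding a centered random constant to $V_1$ does not change $F$. Hence $F(L)=\E\log A_2$, where $A_\kappa=\int_0^Le^{\sqrt\kappa B}$. A formula of Matsumoto and Yor \cite[Section 5]{MY05} states, after rescaling, that
\begin{equation}\label{e.MY}
\E e^{-\lambda/A_\kappa}=\exp\Big(-\frac{2\phi^2}{\kappa L}\Big),\qquad\text{where }\cosh\phi=1+\frac{\kappa\lambda}4,\quad\lambda\ge0.
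\end{equation}
We use $\log A=\int_0^\infty(e^{-\lambda/A}-e^{-\lambda})\,d\lambda/\lambda$ and $d\lambda/\lambda=\coth(\phi/2)\,d\phi$ to obtain
\[
F(L)-F(1)=\int_0^\infty\big(e^{-\phi^2/L}-e^{-\phi^2}\big)\coth(\phi/2)\,d\phi.
\]
Differentiation gives \eqref{e.BD}. The bounds follow from $1\le\coth(\phi/2)\le1+2/\phi$.
\end{proof}

\begin{remark}\label{r.mean}
The identity \eqref{e.mean} is known. It\^o's formula for $\log\int\U(t,x)dx$, stationarity, and rotation invariance give $\gamma_L=\frac L2\E A_1^{-2}$. Expanding \eqref{e.MY} at $\lambda=0$ gives $\E A_1^{-2}=L^{-2}+(12L)^{-1}$.
\end{remark}

\subsection{Proof of Proposition~\ref{p.ibp}}
Let $K_j=k*\rho_j$, so that $|K_j|\le1/2$ and $K_j'=\rho_j-1/L$. For the moment, replace $b,w_1,w_2$ by their Fourier truncations at level $N$, without changing notation. Their covariance is the partial Fourier sum $g_N$ of $g$. The functions $k_N=-g_N'$ are odd, bounded by a universal constant, and converge to $k$ away from $0$. Since $\rho_2'=\rho_2V_2'$,
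\[
\int\rho_1\rho_2-\frac1L=\int K_1'\rho_2=-\int K_1\rho_2V_2'.
\]
By Gaussian integration by parts, multiplication by $-V_2'(y)$ inside an expectation acts as the derivative $\partial_y$ in the direction
\[
\partial_yb=\partial_yV_1=k_N(y-\cdot),\qquad \partial_yV_2=2k_N(y-\cdot).
\]
Using $k_N(0)=0$, we compute
\begin{align*}
(\partial_y\rho_2)(y)&=-2\rho_2(y)(k_N*\rho_2)(y),\\
(\partial_yK_1)(y)&=\big((kk_N)*\rho_1\big)(y)-K_1(y)(k_N*\rho_1)(y).
\end{align*}
Also $|\partial_y\Theta|\le Cn\|b\|_\infty^{2n-1}$.

The truncations are conditional expectations of the original processes. They therefore converge uniformly almost surely, and the exponential moments of their supremum norms stay bounded. Letting $N\to\infty$, we obtain
\begin{equation}\label{e.ibp1}
\E\Big[\Theta\Big(\int\rho_1\rho_2-\frac1L\Big)\Big]
=\E\Big[\Theta\int\rho_2\big(k^2*\rho_1-K_1^2-2K_1K_2\big)\Big]+r,
\end{equation}
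with $r$ obeying the bound claimed for $r_n$.

Substituting $\rho_2=K_2'+1/L$ and using \eqref{e.gk}, we have
\begin{align*}
\int\rho_2(K_1^2+2K_1K_2)&=\int(K_2'K_1^2-K_1'K_2^2)+\frac1L\int\rho_1(g*\rho_1)+\frac2L\int\rho_2(g*\rho_1),\\
\int\rho_2\,(k^2*\rho_1)&=\frac1{12}+\frac2L\int\rho_2(g*\rho_1).
\end{align*}
The first integral on the right changes sign when $w_1$ and $w_2$ are exchanged, while $\Theta$ does not change. So it contributes nothing to \eqref{e.ibp1}. The mixed terms cancel, and the right side of \eqref{e.ibp1} equals
\[
\frac1L\E\Big[\Theta\Big(g(0)-\int\rho_1(g*\rho_1)\Big)\Big]+r.
\]
Finally, multiplication by $V_1(y)$ acts as the derivative that moves $b$ by $g(y-\cdot)$ and $V_1$ by $2g(y-\cdot)$. Hence
\[
\E\Big[\Theta\int\rho_1V_1\Big]=2\,\E\Big[\Theta\Big(g(0)-\int\rho_1(g*\rho_1)\Big)\Big]+Lr',
\]
where $r'$ obeys the same bound as $r$, because $|g|\le L/12$. This proves \eqref{e.ibp}.\qed

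\section{The martingale part and Gaussian fluctuations}\label{s.clt}

From now on $L\ge1$, so $\sigma_L^2\asymp L^{-1/2}$. We write
\[
H_t=h(t,0),\qquad \bar H_t=H_t-\E H_t,\qquad m_p(t)=\|\bar H_t\|_p,\qquad v(t)=\Var H_t.
\]
The increments of the bridge are invariant in law under rotations. Hence $h$ has stationary increments in time and space, and in particular
\begin{equation}\label{e.subadd}
|m_p(s+t)-m_p(s)|\le m_p(t).
\end{equation}

Let $W$ be an independent bridge. We denote by $\E_W$ and $\EE$ the expectations over $W$ alone and over $\eta$ alone. For $f\in C(\T_L)$, let $h^f$ be the solution with initial height $f$, and define
\begin{gather*}
\Phi(f)=\E_W\log\int_0^Le^{f+W},\qquad q_f(y)=\E_W\frac{e^{f(y)+W(y)}}{\int_0^Le^{f+W}},\\
M_t^f=\Phi(h^f(t,\cdot))-\EE\,\Phi(h^f(t,\cdot)),\qquad M_t=M_t^B.
\end{gather*}
The results of \cite[Corollary 2.2 and Proposition 3.1]{DGK23} state that
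\begin{equation}\label{e.decomp}
M_t^f=\int_0^t\!\int_0^Lq_{h^f(s,\cdot)}(y)\,\eta(s,y)\,dy\,ds,\qquad
\bar H_t=M_t+\Phi(B)-\Phi(B_t).
\end{equation}
Thus $M$ is a continuous martingale with $\langle M\rangle_t=\int_0^ta(B_s)ds$ and $\E M_t^2=\sigma_L^2t$. The maps $\Phi$ and $f\mapsto h^f(t,\cdot)$ are $1$-Lipschitz for the supremum norm. Therefore
\begin{equation}\label{e.lip}
|M_t^f-M_t^{f'}|\le2\|f-f'\|_\infty,\qquad \|\bar H_t-M_t\|_p\le C_p\sqrt L.
\end{equation}

\begin{proposition}\label{p.mart}
For all $p<\infty$ and $t>0$, we have $\|M_t\|_p+m_p(t)\le C_p(\sigma_L\sqrt t+\sqrt L)$.
\end{proposition}

\begin{proof}
Put $\Lambda=\sigma_L^2t+L$. By \eqref{e.lip}, it suffices to show $\E M_t^{2n}\le C_n\Lambda^n$ for every integer $n\ge1$. This holds for $n=1$. We use Garsia's induction for increasing processes.

Assume the bound for $n$. Comparing a deterministic $f$ with $B$ through \eqref{e.lip} gives $\EE|M_s^f|^{2n}\le C(\Lambda^n+\|f\|_\infty^{2n})$ for $s\le t$. Let $\mathcal F_s$ be generated by $B$ and the noise up to time $s$. The Markov property and the Burkholder--Davis--Gundy inequality give
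\[
\E\big[(\langle M\rangle_t-\langle M\rangle_s)^n\,\big|\,\mathcal F_s\big]\le C(\Lambda^n+\|B_s\|_\infty^{2n}).
\]
Consequently, by \eqref{e.weight},
\begin{align*}
\E\langle M\rangle_t^{n+1}&=(n+1)\int_0^t\E\big[a(B_s)(\langle M\rangle_t-\langle M\rangle_s)^n\big]ds\\
&\le Ct\big(\sigma_L^2\Lambda^n+L^{n-1/2}\big)\le C\Lambda^{n+1}.
\end{align*}
Another application of Burkholder--Davis--Gundy completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.limit}\textup{(i)}]
Let $\eps=L/(\sigma_L^2t)\asymp L^{3/2}/t$. The distance in question is bounded by Proposition~\ref{p.mart}, so we may assume that $\eps$ is small. Set $n=\lceil\eps^{-1/2}\rceil$ and $T=t/n$.

Let $\xi_j$ be $M_T^0$ computed with the noise in $[(j-1)T,jT]$. These variables are independent, identically distributed and centered. The increment $D_j=M_{jT}-M_{(j-1)T}$ is the same functional with initial height $B_{(j-1)T}$ in place of $0$. Hence the $D_j-\xi_j$ are martingale differences, and $|D_j-\xi_j|\le2\|B_{(j-1)T}\|_\infty$ by \eqref{e.lip}. With $S=\sum_j\xi_j/(\sigma_L\sqrt t)$, orthogonality gives
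\[
\Big\|\frac{M_t}{\sigma_L\sqrt t}-S\Big\|_2+\Big\|\frac{\bar H_t}{\sigma_L\sqrt t}-S\Big\|_2\le C\sqrt{n\eps}\le C\eps^{1/4}.
\]
In particular $\|S\|_2=1+O(\eps^{1/4})$. By \eqref{e.lip} and Proposition~\ref{p.mart}, $\|\xi_j\|_3^2\le C(\sigma_L^2T+L)$. The Berry--Esseen theorem in Wasserstein distance \cite[Chapter 4]{CGS11} therefore yields
\[
d_W\big(S/\|S\|_2,N(0,1)\big)\le C\sum_j\frac{\E|\xi_j|^3}{(\sigma_L^2t)^{3/2}}\le Cn\Big(\frac1n+\eps\Big)^{3/2}\le C\eps^{1/4}.
\]
This proves the bound. Convergence of moments follows from Proposition~\ref{p.mart}.
\end{proof}

\section{Variance bounds}\label{s.var}

\subsection{The polymer endpoint}
Let $\cZ(t,x;s,y)$ be the Green's function of the stochastic heat equation on $\R$ with the periodic noise $\eta$, as in \cite{GK22}. Then $\U(t,x)=\int_\R\cZ(t,x;0,y)e^{B(y)}dy$. The quenched polymer measure $Q_{t,x}$ is the law of the Markov process $\pi$ that runs backward in time from $\pi(t)=x$, with transition density
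\[
y'\mapsto\frac{\cZ(s,y;s',y')\,\U(s',y')}{\U(s,y)},\qquad s'<s.
\]
These definitions also make sense for $L=\infty$ (see \cite{AKQ14}). In that case $\eta$ is a white noise on $\R_+\times\R$ and $B$ is a two-sided Brownian motion, whose law is again invariant.

For $\theta\in\R$, the sheared noise $\eta'(s,y)=\eta(s,y-\theta s)$ has the same law as $\eta$. Mark by a prime the objects built from $\eta'$ and the same $B$. A change of variables in the chaos expansion gives the shear identity
\begin{equation}\label{e.shear}
\cZ(t,x;0,y)e^{\theta y}=e^{\theta x+\theta^2t/2}\,\cZ'(t,x+\theta t;0,y).
\end{equation}

\begin{lemma}\label{l.tail}
For $L\in[1,\infty]$, $p\ge2$, $\tau,u>0$ and $\ell\ge0$,
\[
\E\sup_{|x|\le\ell}Q_{\tau,x}\big(|\pi(0)-x|>u\big)\le C_p\Big(\frac\tau{u^2}\Big)^p\big(1+m_p(\tau)+\sqrt{\ell+u}\big)^p.
\]
\end{lemma}

\begin{proof}
Take $\theta=u/\tau$. The exponential Markov inequality and \eqref{e.shear} give
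\[
Q_{\tau,x}(\pi(0)-x>u)\le\exp\Big(-\frac{u^2}{2\tau}+h'(\tau,x+u)-h(\tau,x)\Big).
\]
We have $h'(\tau,x+u)-h(\tau,x)=\bar H_\tau'-\bar H_\tau+B_\tau'(x+u)-B_\tau(x)$. Its supremum $S$ in absolute value over $|x|\le\ell$ therefore satisfies $\|S\|_p\le2m_p(\tau)+C_p\sqrt{\ell+u}$. The probability above is at most $e^{-u^2/4\tau}+\mathbf 1\{S>u^2/4\tau\}$. Now use $e^{-z}\le C_pz^{-p}$ and Markov's inequality. The left tail is treated with $-\theta$.
\end{proof}

The next estimate accounts for the cancellation in $\Phi(B)-\Phi(B_t)$, which was left open in \cite[Remark 3.3]{DGK23}.

\begin{proposition}\label{p.cov}
For $L<\infty$ and $t>0$, we have $\E(\bar H_t-M_t)^2\le2\,\E\int|\pi(0)|\,dQ_{t,0}$.
\end{proposition}

\begin{proof}
The variables $\Phi(B)$ and $\Phi(B_t)$ have the same law, and $\E[M_t\mid B]=0$. So \eqref{e.decomp} gives
\[
\E(\bar H_t-M_t)^2=2\Cov\big(\Phi(B),\Phi(B)-\Phi(B_t)\big)=2\Cov\big(\Phi(B),G(B)\big),
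\]
where $G(f)=\EE h^f(t,0)$. Both $\Phi$ and $G$ are Lipschitz on $C(\T_L)$. The derivative of $\Phi$ at $f$ is the probability measure $q_f(y)dy$. That of $G$ is the $\EE$-averaged law $\mu_f$ of $\pi(0)$ for the initial height $f$.

Let $B^r=rB+\sqrt{1-r^2}\,\tilde B$, with $\tilde B$ an independent copy of $B$. The Gaussian covariance formula reads
\[
\Cov\big(\Phi(B),G(B)\big)=\int_0^1\E\int_\R\int_0^L\Gamma(y,z)\,q_B(y)\,dy\,\mu_{B^r}(dz)\,dr,
\]
where $\Gamma(y,z)=\E B(y)B(z)$. For $y,z\in[0,L]$ we have $\Gamma(y,z)=y\wedge z-yz/L$. Hence $0\le\Gamma(y,z)\le\Gamma(z,z)\le|z|$ for all real $z$. Since $B^r$ has the law of $B$, the claim follows.
\end{proof}

\subsection{Upper bound}
Integrate Lemma~\ref{l.tail}, with $p=2$ and $\ell=0$, over $u\ge Kt^{2/3}$, where $K\ge1$. This gives
\[
\E\int|\pi(0)|\,dQ_{t,0}\le CKt^{2/3}+CK^{-3}(1+v(t)).
\]
By Proposition~\ref{p.cov}, $v(t)$ is at most $2\sigma_L^2t$ plus four times the left side. Since $v(t)<\infty$, we can absorb it by taking $K$ to be a large constant. Thus
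\begin{equation}\label{e.upper}
v(t)\le C(\sigma_L^2t+t^{2/3}+1),\qquad t>0,\ L\ge1.
\end{equation}

\subsection{Lower bound}
Let $t\ge1$, $u=Kt^{2/3}$ and $\theta=u/t$, with a new constant $K\ge1$ to be chosen.

Suppose first that $L\ge4u$. Then $v(t)\le Ct^{2/3}$ by \eqref{e.upper}. Let $\psi$ be the periodic function that equals $\theta\min(y,4u-y)$ on $[0,4u]$ and vanishes on $[4u,L]$. Its squared Cameron--Martin norm is $4u\theta^2=4K^3$. Keeping only the endpoints in $[0,2u]$ and using \eqref{e.shear}, we get
\[
h^{B+\psi}(t,0)\ge\tfrac12K^2t^{1/3}+h'(t,u)+\log Q'_{t,u}\big(|\pi(0)-u|\le u\big).
\]
Here $h'(t,u)$ has mean $\E H_t$ and variance at most $CKt^{2/3}$. By Lemma~\ref{l.tail}, the last term is at least $-\log2$ outside an event of probability $CK^{-3}$. Fix $K$ so large that
\[
\Pb\big(h^{B+\psi}(t,0)\ge\E H_t+t^{1/3}\big)\ge\tfrac12.
\]
The Cameron--Martin theorem and the Cauchy--Schwarz inequality then give $\Pb(\bar H_t\ge t^{1/3})\ge\frac14e^{-4K^3}$. So $v(t)\ge ct^{2/3}$, and $t/\sqrt L\le t^{2/3}$ in this case.

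Suppose now that $L<4u$. Then $\sigma_L^2t\ge cL$ and $\sigma_L^2t\ge ct^{2/3}$. By \eqref{e.lip}, $\sqrt{v(nt)}\ge\sigma_L\sqrt{nt}-C\sqrt L$, so $v(nt)\ge\sigma_L^2nt/4$ for a universal integer $n$. By \eqref{e.subadd}, $v(t)\ge v(nt)/n^2\ge\sigma_L^2t/(4n)$.

Together with \eqref{e.upper}, the two cases prove
\begin{equation}\label{e.v}
v(t)\asymp tL^{-1/2}+t^{2/3},\qquad t,L\ge1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.var} for $p=2$]
We have $h(t,x)=H_t+B_t(x)$ and $|x|/2\le\Var B_t(x)\le|x|$. The upper bound follows, and so does $|x|\le4\Var h(t,x)+4v(t)$. Next, write
\[
h(2t,0)=h(t,x)+[h(2t,0)-h(t,x)].
\]
By stationarity of increments and reflection symmetry, both summands have the law of $h(t,x)$. Hence $4\Var h(t,x)\ge v(2t)\asymp v(t)$, and \eqref{e.v} gives the lower bound.
\end{proof}

\section{Confinement of the polymer}\label{s.conf}

We observe $\pi$ only at dyadic multiples of $t$. For a closed interval $J$, define
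\[
h_J(t,x)=h(t,x)+\log Q_{t,x}(\pi\text{ stays in }J).
\]
If the constraint is imposed on finer and finer dyadic grids, the kernels in the chaos expansion decrease to those of Brownian motion killed on leaving $J$. So $e^{h_J}$ solves the stochastic heat equation on $J$ with Dirichlet boundary conditions. It is a functional of $B|_J$ and of the noise in $[0,t]\times J$, and \emph{this functional is the same for every $L\in(|J|,\infty]$}.

The dependence on $L$ thus enters only through the law of $B|_J$. If $|J|=r<L$ and $z$ is the increment of $B$ across $J$, then the increments of $B$ on $J$ have density
\begin{equation}\label{e.dens}
f_L=\sqrt{\frac L{L-r}}\,\exp\Big(-\frac{z^2}{2(L-r)}\Big)
\end{equation}
with respect to Wiener measure.

\begin{lemma}\label{l.conf}
Let $L\in[1,\infty]$, $p\ge2$ and $t,\ell>0$. Suppose that $1+m_p(\tau)\le A\sqrt\ell$ for all $\tau\le t$. Then, outside an event of probability at most $C_{p,A}(t\ell^{-3/2})^p$,
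\[
Q_{t,x}\big(\sup|\pi-x|>\ell\big)\le\tfrac12\qquad\text{for all }|x|\le\ell.
\]
In particular, $0\le h(t,x)-h_J(t,x)\le\log2$ for such $x$ whenever $[x-\ell,x+\ell]\subset J$.
\end{lemma}

\begin{proof}
For $j\ge0$, put $\tau_j=2^{-j}t$ and $u_j=c\ell2^{-j/8}$, with $c$ chosen so that $\sum_ju_j=\ell$. Call a dyadic time interval of length $\tau_j$ bad if $\pi$ moves by more than $u_j$ across it. A dyadic time of level $j$ is reached from $t$ by at most one step of each level $0,\dots,j$. So if no interval is bad, then $\sup|\pi-x|\le\ell$.

Otherwise, take the smallest level containing a bad interval, and the bad interval of that level closest to $t$. At its upper end, $\pi$ is within $\ell$ of $x$. By the Markov property, the probability in the statement is at most
\[
\sum_{j\ge0}\sum_{i=1}^{2^j}\sup_{|y|\le2\ell}Q_{i\tau_j,y}\big(|\pi((i-1)\tau_j)-y|>u_j\big).
\]
By stationarity and Lemma~\ref{l.tail}, the expectation of this sum is at most
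\[
C\sum_j2^j\big(\tau_j\sqrt\ell/u_j^2\big)^p\le C(t\ell^{-3/2})^p\sum_j2^{j-3pj/4}.
\]
The series converges, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Higher moments}
We compare the torus with a smaller one, on which Proposition~\ref{p.mart} is nearly sharp.

\begin{proof}[Proof of Theorem~\ref{t.var} for general $p$]
It suffices to prove that
\begin{equation}\label{e.mp}
m_p(t)\le C_p(\sigma_L\sqrt t+t^{1/3}+1),\qquad t>0,\ L\ge1.
\end{equation}
Indeed, the upper bound in \eqref{e.main} then follows from $h(t,x)=H_t+B_t(x)$. The lower bound follows from the case $p=2$ by H\"older's inequality, interpolating between $L^1$ and $L^4$.

By \eqref{e.upper}, the bound \eqref{e.mp} holds for $p=2$. We assume it for $p$ and prove it for $2p$. Proposition~\ref{p.mart} covers $t\ge L^{3/2}$, and \eqref{e.subadd} reduces $t<1$ to $t\in[1,2]$. For $1\le t\le L^{3/2}$, it is enough to show
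\begin{equation}\label{e.tail}
\Pb(|\bar H_t|>st^{1/3})\le Cs^{-9p/4},\qquad s\ge4.
\end{equation}
Let $\ell=s^{3/2}t^{2/3}$. If $\ell\ge L$, then $m_q(t)\le C_qs^{3/4}t^{1/3}$ by Proposition~\ref{p.mart}. Markov's inequality with $q=9p$ gives \eqref{e.tail}.

If $\ell<L$, put $J=[-\ell/8,\ell/8]$, and write $\Pb_L$ and $\Pb_\ell$ for the laws on the two tori. Consider the event
\[
E=\{|h_J(t,0)+\gamma_\ell t|>st^{1/3}/2\}.
\]
By \eqref{e.mean}, $|\gamma_L-\gamma_\ell|t\le t^{1/3}/2$. The induction hypothesis allows us to apply Lemma~\ref{l.conf} on $\T_L$ with exponent $p$, so
\[
\Pb_L(|\bar H_t|>st^{1/3})\le Cs^{-9p/4}+\Pb_L(E).
\]
On $\T_\ell$, Proposition~\ref{p.mart} gives $m_q(\tau)\le C_q\sqrt\ell$ for every $q$ and all $\tau\le t$. Lemma~\ref{l.conf} and Markov's inequality then give $\Pb_\ell(E)\le C_qs^{-q/4}$.

Finally, \eqref{e.dens} shows that $f_L/f_\ell\le\exp(2z^2/3\ell)$. Under $\Pb_\ell$, the variable $z$ is centered Gaussian with variance $3\ell/16$, so $f_L/f_\ell$ has second moment at most $\sqrt2$. Thus $\Pb_L(E)\le C\,\Pb_\ell(E)^{1/2}$. Taking $q=18p$ proves \eqref{e.tail}.
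\end{proof}

\subsection{The sub-relaxation regime}
We use two results for $L=\infty$. By \cite{BQS11}, $v(t)\le Ct^{2/3}$ for all large $t$. With \eqref{e.subadd}, this gives
\begin{equation}\label{e.line}
m_2(t)\le C(1+t^{1/3}),\qquad t>0,\ L=\infty.
\end{equation}
By \cite[Theorem 1.2]{BCFV15}, $(H_t+t/24)/(t/2)^{1/3}\Rightarrow\chi$ as $t\to\infty$ when $L=\infty$.

\begin{proof}[Proof of Theorem~\ref{t.limit}\textup{(iii)}]
Take $\ell=(Lt^{2/3})^{1/2}$ and $J=[-\ell,\ell]$. By \eqref{e.upper} and \eqref{e.line}, Lemma~\ref{l.conf} applies with $p=2$ both on $\T_L$ and on the line. In both cases $|H_t-h_J(t,0)|\le\log2$ outside an event of probability $Ct^2/\ell^3\to0$. By \eqref{e.dens}, the two laws of $h_J(t,0)$ are within total variation distance $\sqrt{L/(L-2\ell)}-1\to0$. So the limit on the torus is the same as on the line. Since $\E H_t+t/24=-t/2L=o(t^{1/3})$, Theorem~\ref{t.var} gives convergence of all moments.
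\end{proof}

\section{The relaxation regime}\label{s.relax}

\subsection{Known scaling limits}
Let $\cL$ be the directed landscape on the line. We use the following results.

\smallskip
(a) \cite[Theorem 1.6]{Wu23}. Let $\cZ^\infty$ be the Green's function for $L=\infty$, and fix $\delta>0$. As $L\to\infty$, in law and locally uniformly in $(x,y)$,
\[
\sqrt{2/L}\,\big[\log\cZ^\infty(\delta T_L,Lx;0,Ly)+\delta T_L/24\big]\Rightarrow\cL(y,0;x,\delta).
\]

(b) The shape bound \cite[Corollary 10.7]{DOV22} implies that, for $\delta\le1$ and $p<\infty$,
\[
\Big\|\sup_{|x|,|y|\le3}\big|\cL(y,0;x,\delta)+(x-y)^2/\delta\big|\Big\|_p\le C_p\delta^{1/4}.
\]

(c) Consider last passage percolation on $\Z^2$ with independent exponential weights of mean one. For an integer $N=(2n)^{2/3}$, identify $(x,s)$ with $(ns+Nx,ns-Nx)$, up to rounding. Subtract $4n$ times the elapsed time from each passage time, and divide by $2^{4/3}n^{1/3}$. As $N\to\infty$, the result converges in law to $\cL$, locally uniformly \cite{DV21}. For large $N$, the geodesic from $(x,0)$ to $(x,\delta)$ leaves $[x-r,x+r]$ with probability at most $Ce^{-cr^3/\delta^2}$ \cite[Appendix C]{BGZ21}.

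(d) \cite[Theorems B and C]{ACS26}. Make the weights in (c) periodic under the shift by $(N,-N)$, and take passage times on the resulting cylinder. The rescaled field then converges in law to $\Lp$, locally uniformly. The limit is continuous, has independent and stationary increments in time, and satisfies
\[
\Lp(y,s;x,t)=\max_{z\in\T}\big[\Lp(y,s;z,u)+\Lp(z,u;x,t)\big],\qquad s<u<t.
\]

\subsection{From arcs to the circle}
Fix a small time step $\delta$. For $f\in C(\T)$, let $\Psi^Lf$ be the value at time $\delta$ of the rescaled solution \eqref{e.scale} with rescaled initial height $f$. Let
\[
\Psi^\infty f(x)=\max_{y\in\T}\big[f(y)+\Lp(y,0;x,\delta)\big].
\]
Let $I$ be a closed arc of length $1-2w$, where $0<w\le1/10$, and let $I^+$ be its closed $w/2$-neighborhood. We lift them to intervals in $[-3,3]$ and set
\[
Rf(x)=\max_{y\in I^+}\big[f(y)+\cL(y,0;x,\delta)\big],\qquad x\in I.
\]
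For fixed $f$, let $d_I^L(f)$ be the bounded Lipschitz distance between the laws of $(\Psi^Lf)|_I$ and $Rf$ in $C(I)$. The test functions are those that are bounded by $1$ and $1$-Lipschitz.

\begin{proposition}\label{p.local}
For all sufficiently small $\delta$, with $C$ depending on $w$,
\[
\limsup_{L\to\infty}\E d_I^L(\fb)+\E d_I^\infty(\fb)+\Pb\Big(\sup_I|R\fb-\fb|>2\delta^{1/5}\Big)\le C\delta^2.
\]
\end{proposition}

We postpone the proof to Section~\ref{ss.local}. Below, $o(1)$ refers to $L\to\infty$ with $\delta$ fixed. Two arcs cover $\T$, so testing against a $\delta^{-1/5}$-Lipschitz cutoff gives
\begin{equation}\label{e.small}
\Pb\big(\|\Psi\fb-\fb\|_\infty>3\delta^{1/5}\big)\le C\delta^{9/5}+o(1),\qquad\Psi\in\{\Psi^L,\Psi^\infty\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.limit}\textup{(ii)}]
Fix points $(\tau_j,x_j)$, $j\le m$. For now, assume that the $\tau_j$ are rational, and take $\delta$ so that all $\tau_j/\delta$ are integers. Let $\varphi:\R^m\to[-1,1]$ be $1$-Lipschitz for the maximum norm.

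\emph{Step 1: replacement of one time step.}
For $s\in\delta\Z_{\ge0}$, consider the process that follows $\fh_L$ up to time $s$ and is then evolved by an independent $\Lp$. Let $e(s)$ be the expectation of $\varphi$ applied to its values at the $m$ points. We claim that
\begin{equation}\label{e.step}
|e(s+\delta)-e(s)|\le C\delta^{6/5}+o(1).
\end{equation}
Summing over $O(1/\delta)$ steps, and letting $L\to\infty$ and then $\delta\to0$, will prove the convergence.

Condition on the history of $\fh_L$ up to time $s$. Put $f=\fh_L(s,\cdot)-\fh_L(s,0)$, which has the law of $\fb$. Suppose that the profile at time $s+\delta$ is $\fh_L(s,0)+\zeta$ and that $\Lp$ is used afterward. The $j$th value is then already determined if $\tau_j\le s$. Otherwise it equals
\[
\fh_L(s,0)+\max_\T(\zeta+\ell_j),\qquad \ell_j=\Lp(\cdot,s+\delta;x_j,\tau_j).
\]
When $\tau_j=s+\delta$, we read $\ell_j$ as $0$ at $x_j$ and $-\infty$ elsewhere. Let $F(\zeta)$ be $\varphi$ of these values, averaged over the $\ell_j$. The function $F$ depends on the history, is bounded by $1$, and is $1$-Lipschitz. By (d),
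\[
e(s+\delta)-e(s)=\E F(\Psi^Lf)-\E F(\Psi^\infty f),
\]
where the maps $\Psi^L,\Psi^\infty$ are independent of the history and of the $\ell_j$.

\emph{Step 2: inclusion--exclusion.}
Let $K=7m$, $w=1/(10K)$ and $z_i=(i-\frac12)/K$ for $1\le i\le K$. The arcs $A_i=[z_i-2w,z_i+2w]$ are disjoint and avoid $0$. Choose continuous $\chi_i:\T\to[0,1]$, supported in $A_i$ and equal to $1$ on $[z_i-w,z_i+w]$. For $\Psi\in\{\Psi^L,\Psi^\infty\}$ and $S\subset\{1,\dots,K\}$, define
\[
f_S=f+\Big(1-\sum_{i\in S}\chi_i\Big)(\Psi f-f),\qquad D=\sum_S(-1)^{|S|}F(f_S).
\]
Note that $f_\emptyset=\Psi f$. If $i\in S$, then $f_S$ is a $1$-Lipschitz function of the restriction of $\Psi f$ to the arc $\T\setminus(z_i-w,z_i+w)$. By Proposition~\ref{p.local}, for $S\ne\emptyset$ the values of $\E F(f_S)$ for the two choices of $\Psi$ differ by at most $C\delta^2+o(1)$. It remains to bound $\E|D|$ for each choice.

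\emph{Step 3: near-maxima.}
Put $\eps=3\delta^{1/5}$, and suppose that $\|\Psi f-f\|_\infty\le\eps$. Then $\|f_S-f\|_\infty\le\eps$ for every $S$. Say that $i$ is relevant for $j$ if $\tau_j>s$ and
\[
\max_{A_i}(f+\ell_j)\ge\max_\T(f+\ell_j)-2\eps.
\]
If $i$ is not relevant for $j$, then the $j$th value does not depend on whether $i\in S$. So if some $i$ is relevant for no $j$, the alternating sum vanishes for this realization of the $\ell_j$. Otherwise, some $j$ has at least seven relevant indices.

Fix $j$ and seven indices, and condition on $\ell_j$, which is independent of $f$. Choose smooth functions $\psi_i$, one for each of these indices, that vanish at $0$, equal $1$ on $A_i$, and vanish on the other arcs. Orthogonal projection in the Cameron--Martin space gives $f=\sum_i\xi_i\psi_i+f^\perp$. Here $(\xi_i)$ is a nondegenerate Gaussian vector in $\R^7$, independent of $f^\perp$. Since
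\[
\max_{A_i}(f+\ell_j)=\xi_i+\max_{A_i}(f^\perp+\ell_j),
\]
the seven maxima are finite and within $2\eps$ of each other with probability at most $C\eps^6$. With \eqref{e.small}, this gives $\E|D|\le C\delta^{6/5}+o(1)$, and \eqref{e.step} follows.

\emph{Step 4: conclusion.}
By \eqref{e.mean} and \eqref{e.upper}, for $0\le\tau'-\tau\le1$ we have
\[
\E|\fh_L(\tau',x)-\fh_L(\tau,x)|^2\le C\big((\tau'-\tau)^{2/3}+1/L\big).
\]
Since $\fh$ is continuous, the convergence extends to arbitrary times, and also to times that converge as $L\to\infty$. Theorem~\ref{t.var} and \eqref{e.mean} bound $\fh_L(\tau,x)$ in every $L^p$, so all moments converge.
\end{proof}

\subsection{Proof of Proposition~\ref{p.local}}\label{ss.local}
By (b) and the modulus of continuity of $\fb$ at scale $\sqrt\delta$, the following bounds hold for all $|x|,|y|\le3$ outside an event of probability $C\delta^2$:
\begin{equation}\label{e.good}
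|\fb(x)-\fb(y)|\le\delta^{1/5}+\frac{(x-y)^2}{2\delta},\qquad
\Big|\cL(y,0;x,\delta)+\frac{(x-y)^2}\delta\Big|\le\delta^{1/5}.
\end{equation}
They imply $|R\fb-\fb|\le2\delta^{1/5}$ on $I$. They also imply that, on any interval in $[-3,3]$ containing $x$, every maximizer of $\fb+\cL(\cdot,0;x,\delta)$ is within $3\delta^{3/5}$ of $x$.

\emph{The KPZ equation.}
Put $t=\delta T_L$, $J=LI^+$ and $\ell=wL/2$. Apply Lemma~\ref{l.conf} with $p=2$ on $O(1/w)$ translates of $[-\ell,\ell]$. Outside an event of probability $C\delta^2$, we obtain
\begin{equation}\label{e.hJ}
0\le h(t,x)-h_J(t,x)\le\log2,\qquad x\in LI\cap\mathbb Q.
\end{equation}
This holds both on the torus and on the line.

Take a whole-line noise that agrees with $\eta$ on $J$, and set
\[
\tilde h(x)=\log\int_J\cZ^\infty(t,x;0,y)e^{B(y)}dy\ge h_J(t,x).
\]
If $B$ is a Brownian motion, then $\tilde h$ is at most the whole-line solution. By \eqref{e.hJ}, the event that $\tilde h-h_J(t,\cdot)>\log2$ somewhere on $LI\cap\mathbb Q$ then has probability at most $C\delta^2$. This event depends on $B$ only through its increments on $J$, and the density \eqref{e.dens} is at most $w^{-1/2}$. So the same bound holds for the bridge, with a larger constant.

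By continuity, the solution on the torus therefore satisfies $|h(t,\cdot)-\tilde h|\le\log2$ on $LI$, outside an event of probability $C\delta^2$. For each fixed rescaled initial height $f$, (a) and Laplace's method show that the rescaled $\tilde h$ converges in law to $Rf$ in $C(I)$. Bounded convergence gives $\limsup_L\E d_I^L(\fb)\le C\delta^2$.

\emph{The periodic landscape.}
We work with the models in (c) and (d), in rescaled coordinates. To the weight of each path we add the value of $\fb$ at its starting point. An event will be called likely if its complement has probability at most $C\delta^2+o(1)$ as $N\to\infty$. Fix $r\le w/4$ with $1/r$ an integer.

First consider the planar model. Let $J'\subset[-3,3]$ be an interval containing the $r$-neighborhood of an interval $J$. It is likely that, for every $x\in J$, the best path from $J'\times\{0\}$ to $(x,\delta)$ stays within $r$ of $J$. Indeed, by (c) and \eqref{e.good}, its starting point is within $r/2$ of $J$. The path then lies between the two geodesics that join $(y,0)$ to $(y,\delta)$, for the two points $y$ at distance $r/2$ from $J$. These are controlled by the tail bound in (c).

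Next consider the periodic model, lifted to the plane. For $y\in r\Z$, let $\pi_y$ be the best path to $(y,\delta)$ among those confined to $[y-\frac14,y+\frac14]$. The weights in this strip are independent, so $\pi_y$ is almost surely unique. By the planar statement and periodicity, it is likely that every $\pi_y$ stays within $r$ of $y$.

On this event, an unrestricted best path $\pi$ to any $(x,\delta)$ stays within $2r$ of $x$. To see this, suppose that its rightmost position is $z>x+2r$, and choose $y\in r\Z\cap[z-2r,z-r)$. Then $\pi$ ends to the left of $\pi_y$, but it is strictly to the right of $\pi_y$ when it visits $z$. Take the maximal time interval around that visit on which $\pi$ is strictly to the right of $\pi_y$. It ends at a common vertex, and it begins at a common vertex or at time $0$. On this interval $\pi$ lies in $[y-r,y+2r]$. Exchanging the two pieces produces admissible paths for both problems, with the same total weight. Both must then be optimal, contradicting the uniqueness of $\pi_y$. The left side is symmetric.

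Finally, couple the planar and periodic weights so that they agree in the strip over $I^+$, which has width less than $1$. It is then likely that, for all $x\in I$, the periodic optimum and the planar optimum over starting points in $I^+$ both equal the optimum over paths in this strip. Letting $N\to\infty$, and using (c), (d) and Fatou's lemma, we obtain $\E d_I^\infty(\fb)\le C\delta^2$.\qed

\section{Further discussions}\label{s.disc}

\subsection{Other initial data}
We have $|h^f-h|\le\|f-B\|_\infty$. Hence the Gaussian limit in Theorem~\ref{t.limit}(i) holds for any continuous periodic initial heights with $\|f\|_\infty=o(\sigma_L\sqrt t)$, as $t/L^{3/2}\to\infty$.

Part (ii) holds with $\fb$ replaced by any fixed $f\in C(\T)$. To see this, assume $f(0)=0$. In the proof above, $\varphi$ may be multiplied by the indicator of $\{\|\fb-f\|_\infty<\eps\}$, since this event belongs to the history at every step. The event has positive probability, so the convergence holds conditionally on it. Both evolutions are $1$-Lipschitz in the initial height, so we can then let $\eps\to0$.

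\subsection{The crossover variance}
Passing to the limit in \eqref{e.mean}, \eqref{e.lip} and \eqref{e.main} gives, for all $\tau>0$,
\[
\E\fh(\tau,0)=-\frac\tau2,\qquad
\Var\fh(\tau,0)\asymp\tau+\tau^{2/3},\qquad
\Var\fh(\tau,0)=\frac{\sqrt{2\pi}}4\tau+O(1+\sqrt\tau).
\]
We do not obtain a closed formula for this variance at finite $\tau$. Our proofs also use the Gaussian invariant measure throughout, so they do not address the spatially colored noise discussed in \cite{DGK23}.

\end{document}
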